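# Sets with small boundary are dense in large subcubes: a proof of the Kahn–Kalai isoperimetric conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kahn and Kalai conjectured that an increasing subset of the $p$-biased cube with measure $\alpha$ and edge boundary $O(\alpha\log(1/\alpha))$ has density at least $(1+c)\alpha$ in some subcube of codimension $O(\log(1/\alpha))$. We prove this for all $p$, with density $\alpha^\varepsilon$ for any fixed $\varepsilon>0$. The tradeoff between codimension and density is optimal. For the uniform measure no monotonicity is needed, which proves a conjecture of Ellis. The conclusion persists for Talagrand's boundary $\mathbf E h_A^\beta$ for every $\beta>\frac12$, and fails at $\beta=\frac12$.

## 1. Introduction

Let $\mu=\mu_p$ be the product measure on $\{0,1\}^n$ in which each coordinate equals $1$ with probability $p$, and let $\mathbf E$ denote expectation under $\mu$. Put $q=1-p$. Write $x^i$ for $x$ with coordinate $i$ flipped. For $A\subset\{0,1\}^n$ let
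$$h_A(x)=\mathbf 1_A(x)\,\#\{i: x^i\notin A\}.$$
A subcube $Q$ is obtained by fixing $\operatorname{codim}Q$ coordinates. We write $Q_S=\{x:x_i=1\text{ for all }i\in S\}$. Logarithms are natural unless indicated.

For $p=\frac12$ and $\alpha=\mu(A)\le\frac12$, the sharp isoperimetric inequality is
$$\mathbf E h_A^\beta\ge \alpha\,(\log_2(1/\alpha))^\beta\qquad(\beta\ge\tfrac12),\tag{1.1}$$
with equality for subcubes. The case $\beta=1$ is classical. Following Talagrand [20], Kahn–Park [13] and Beltran–Ivanisvili–Madrid [1], it was proved for $\beta\ge0.50057$ by Durcik, Ivanisvili and Roos [2], and for $\beta=\frac12$ by Durcik, Ivanisvili, Roos and Xie [3].

This paper concerns the inverse problem: if (1.1) is tight up to a constant factor, must subcubes be responsible? For increasing $A$ and any $p$, Russo's formula gives $\mathbf Eh_A=p\frac{d}{dp}\mu_p(A)$, so this is also a question about thresholds.

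**Conjecture** (Kahn–Kalai [12, Conjecture 4.1(a); 6(a) in the arXiv version]). *For every $L$ there are $K,c>0$ such that the following holds for all $n$ and $p$. If $A$ is increasing, $\alpha=\mu_p(A)\in(0,1)$, and*
$$\mathbf Eh_A\le L\,\alpha\log(1/\alpha),\tag{1.2}$$
*then some $S$ with $|S|\le K\log(1/\alpha)$ satisfies $\mu_p(A\mid Q_S)\ge(1+c)\alpha$.*

This is distinct from the expectation-threshold conjecture of the same paper, which Park and Pham proved. Ellis [5, Conjecture 13] conjectured the analogue for arbitrary sets and arbitrary subcubes when $p=\frac12$.

### Previous results

*Sets of constant measure* are covered by the theorems of Friedgut [9, 10], Bourgain [10, Appendix] and Hatami [11]. Liu and Meng [18] recently proved Friedgut's DNF conjecture; see also Filmus–Minzer [8]. Eldan, Kindler, Lifshitz and Minzer [4] extended the junta theorem to moments $\beta>\frac12$ of the sensitivity. These results have additive error terms and do not give the conjecture as $\alpha\to0$.

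*Sets very close to equality* in (1.1) with $\beta=1$ were described by Ellis [5], Ellis–Keller–Lifshitz [6], Keevash–Long [15] and Keller–Lifshitz [16].

The strongest result toward the conjecture that I know is due to Keevash, Lifshitz, Long and Minzer [14]. For increasing $A$, $p\le\frac12$ and $s\ge1$ with $\mathbf Eh_A<s\alpha$, they find $S$ with $|S|\le Cs$ and $\mu(A\mid Q_S)\ge e^{-Cs}$, where $C$ is absolute. Under (1.2) this gives a density increase only when $L$ is below a small absolute constant.

### New results

In all three statements below, $A$ is nonempty, $\alpha=\mu_p(A)$, and

$$\text{either } A \text{ is increasing and } 0<p<1,\quad\text{or } A \text{ is arbitrary and } p=\tfrac12.$$

For increasing $A$, the subcube found can be taken of the form $Q_S$.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $s=\mathbf Eh_A/\alpha$ and $0<\delta\le1$. Then some subcube $Q$ satisfies*
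$$\operatorname{codim}Q\le e^{C/\delta}s,\qquad \mu_p(A\mid Q)\ge e^{-\delta s}.$$
*Moreover, if $p=\frac12$ and $0<\theta<1$, the subcubes with $\operatorname{codim}Q\le e^{C/(\delta\theta)}s$ and $\mu(A\mid Q)\ge e^{-\delta s}$ cover all but a $\theta$ fraction of $A$.*

The factor $e^{C/\delta}$ is optimal up to the value of $C$ (Section 7).

**Corollary 2.** *Let $L\ge1$ and $0<\varepsilon<1$. If (1.2) holds, then some subcube satisfies*
$$\operatorname{codim}Q\le Le^{CL/\varepsilon}\log(1/\alpha),\qquad \mu_p(A\mid Q)\ge\alpha^\varepsilon .$$
*In particular, the conjectures of Kahn–Kalai and of Ellis stated above are true.*

*Proof.* Take $\delta=\varepsilon/L$ in Theorem 1. For the conjectures take $\varepsilon=\frac12$ and $K=Le^{2CL}$. Since $\sqrt\alpha>\alpha$, the subcube has codimension at least $1$. Thus $\log(1/\alpha)\ge1/K$, and $\sqrt\alpha\ge e^{1/(2K)}\alpha$. ∎

For increasing sets, Theorem 1 also gives density $1-\varepsilon$ in codimension $\exp(O(1+s/\varepsilon))$. The corresponding bound in [11] is $\exp(O(\lceil \mathbf Eh_A\rceil^2\alpha^{-2}\varepsilon^{-2}))$.

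The last result is an inverse theorem for (1.1) in the whole range above the critical exponent.

**Theorem 3.** *Let $\frac12<\beta\le1$, $L\ge1$ and $0<\varepsilon<1$. There is $K=K(\beta,L,\varepsilon)$ such that, if $\alpha\le\frac12$ and*
$$\mathbf Eh_A^\beta\le L\,\alpha\,(\log(1/\alpha))^\beta,$$
*then $A$ has density at least $\alpha^\varepsilon$ in some subcube of codimension at most $K\log(1/\alpha)$. The statement is false for $\beta=\frac12$.*

### Method

As in [2, 13, 20], we use induction on the dimension and a two-point inequality. The new ingredient is a nonlinear way to remove a coordinate. We split the marginal of a function $f$ as $u+pv$, where $v$ records where that coordinate matters. The splitting does not increase an $L^r$ Dirichlet energy with $1<r<2$. If the coordinate has small influence, then $v$ is small, and this gains enough entropy to pay for removing the coordinate. A gain of this kind also drives the proofs of the KKL theorem by Falik–Samorodnitsky [7] and Rossignol [19].

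For small $p$, the function $v$ must be small on all subcubes $Q_S$ at once, in the spirit of the global functions of [14]. We obtain this from the first-order conditions for an extremal counterexample. All proofs are self-contained and use no computer assistance.

## 2. A functional inequality

### Reduction to $p\le\frac12$

Suppose $A$ is increasing and $p>\frac12$. Write each $x_i$ as the maximum of a block of $k$ independent bits of bias $1-q^{1/k}\le\frac12$. The preimage $A'$ of $A$ is increasing and has measure $\alpha$. A flip can leave $A'$ only by removing the unique $1$ of a block, so $h_{A'}(y)\le h_A(x(y))$. Fixing some bits to $1$ has the same effect as fixing the corresponding $x_i$ to $1$. Hence Theorems 1 and 3 for $A'$ imply them for $A$.

### Statement

Write $\mathbf E_Q$ for the average over $Q$, and $\mathbf E_S=\mathbf E_{Q_S}$. We treat two settings in parallel.

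* **Uniform setting.** Here $p=\frac12$. All subcubes and all functions $g\ge0$ are *admissible*. Put $N(f)=\mathbf Ef$.
* **Monotone setting.** Here $p\le\frac12$. The admissible subcubes are the $Q_S$, and the admissible functions are the increasing $g\ge0$. Put $N(f)=\max_S6^{-|S|}\mathbf E_Sf$.

Call $g$ *$\eta$-flat* if it is admissible and $\mathbf E_Qg\le e^{\eta\operatorname{codim}Q}$ for every admissible $Q$, including the whole cube.

Fix $r\in(1,2)$. For $y,z\ge0$ and $f:\{0,1\}^n\to[0,\infty)$ define
$$d(y,z)=|y^{1/r}-z^{1/r}|^r,\qquad \mathcal E_i(f)=p\,\mathbf E\,d(f(x),f(x^i)),\qquad \mathcal E(f)=\sum_i\mathcal E_i(f).$$
We use the convention $0\log0=0$.

**Theorem 4.** *There is $M=M(r)\ge1$ such that the following holds in both settings. Let $0<\delta\le1$ and $\eta=e^{-M/\delta}$. For every $\eta$-flat $g$ and every $f\ge0$,*
$$\mathbf E[f\log g]+\delta\,\mathbf E\Big[f\log\frac f{N(f)}\Big]\le M\delta\,\mathcal E(f).\tag{2.1}$$

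The function $f$ need not be increasing in either setting.

Suppose $f\not\equiv0$ is supported on a set $B$ with $\mathbf 1_B$ admissible. Apply (2.1) to $g=\mathbf 1_B/Z$, where $Z$ is the maximum of $e^{-\eta\operatorname{codim}Q}\mu(B\mid Q)$ over admissible $Q$. This gives an admissible $Q$ with
$$\eta\operatorname{codim}Q+\log\frac1{\mu(B\mid Q)}\le\delta\,\frac{M\mathcal E(f)-\mathbf E[f\log(f/N(f))]}{\mathbf Ef}.\tag{2.2}$$

### Proof of Theorem 1 from Theorem 4

We may assume $s>0$, since otherwise $A$ is the whole cube. Take $r=\frac32$, $C=M^2$ and $f=\mathbf 1_A$. In both settings $\mathcal E(f)=\mathbf Eh_A=\alpha s$. Also $N(f)\le1$, so $\mathbf E[f\log(f/N(f))]\ge0$. Use (2.2) with $B=A$ and with $\delta/M$ in place of $\delta$:
$$e^{-C/\delta}\operatorname{codim}Q+\log\frac1{\mu(A\mid Q)}\le\delta s .$$
Both terms on the left are nonnegative, so the first assertion follows.

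For the second assertion, work in the uniform setting and put $\Lambda=\delta s$ and $\eta=e^{-C/(\delta\theta)}$. Call $Q$ *good* if $\operatorname{codim}Q\le\Lambda/\eta$ and $\mu(A\mid Q)\ge e^{-\Lambda}$. Let $A'$ be the set of points of $A$ lying in no good subcube, and put $g=e^\Lambda\mathbf 1_{A'}+\mathbf 1_{A\setminus A'}$. This function is $\eta$-flat:

* If $Q$ is good, then $g\le1$ on $Q$.
* If $\mu(A\mid Q)<e^{-\Lambda}$, then $\mathbf E_Qg\le1$.
* If $\operatorname{codim}Q>\Lambda/\eta$, then $\mathbf E_Qg\le e^\Lambda\le e^{\eta\operatorname{codim}Q}$.

Now (2.1), with $\delta\theta/M$ in place of $\delta$, gives $\Lambda\mu(A')\le\delta\theta\alpha s$. Hence $\mu(A')\le\theta\alpha$. ∎

## 3. The splitting lemma

For $a,b\ge0$ put
$$\operatorname{Ent}(a,b)=qa\log a+pb\log b-(qa+pb)\log(qa+pb).$$
This function is jointly convex. The log-sum inequality says that for $y,z>0$,
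$$qa\log y+pb\log z\le(qa+pb)\log(qy+pz)+\operatorname{Ent}(a,b).\tag{3.1}$$
We write $y^{\langle c\rangle}=\operatorname{sgn}(y)|y|^c$.

**Lemma 5.** *There is $C_0=C_0(r)$ such that for every $p\le\frac12$ there are continuous functions $u,v\ge0$ on $\{(a,b):0\le a\le b\}$ with the following properties.*

1. *$u+pv=qa+pb$, $\ v\le b-a$, and $v\le d(a,b)$.*
2. *If $(a,b)\mapsto(u,v)$ and $(a',b')\mapsto(u',v')$, then*
$$d(u,u')+p\,d(v,v')\le q\,d(a,a')+p\,d(b,b').$$
3. *$\operatorname{Ent}(a,b-v)\le C_0\,pv$. If $p=\frac12$, then also $\operatorname{Ent}(a,b)\le C_0\,pv$.*
4. *$qa\log a+pb\log b-u\log u-pv\log v\le C_0\,p\,d(a,b)$.*

*Proof.* Put $\gamma=(r-1)/24$. For $R\ge1$ let
$$\kappa(R)=(1-R^{-\gamma})^2,\qquad w(R)=R(1-\kappa(R))=2R^{1-\gamma}-R^{1-2\gamma}.$$
Then $w(1)=1$, $w'>0$ and $w(R)\to\infty$. So the function $(1-pw(R))/(qR)$ decreases from $1$ to $0$ on $[1,w^{-1}(1/p)]$, with negative derivative. For $b>0$, define $R$ in this interval, and then $u$ and $v$, by
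$$\frac ab=\frac{1-pw(R)}{qR},\qquad u=\frac bR,\qquad v=b\,\kappa(R).$$
Put $u=v=0$ at $(0,0)$. These functions are continuous, and they are smooth and positive on $0<a<b$. In checking 1, 3 and 4 we may assume $b>0$.

*Property 1.* By definition,
$$qa=u(1-pw),\qquad b-v=uw.\tag{3.2}$$
Thus $qa+p(b-v)=u$, and $a\le u\le b-v$ because $w\ge1$. Since $a/b\le1/R$ and $\gamma\le1/r$,
$$d(a,b)\ge b(1-R^{-1/r})^r\ge b\,\kappa^{r/2}\ge v.\tag{3.3}$$

*Property 2.* We must show that $(a^{1/r},b^{1/r})\mapsto(u^{1/r},v^{1/r})$ is a contraction from $\ell^r$ with weights $(q,p)$ to $\ell^r$ with weights $(1,p)$. Its domain is convex, so it suffices to bound its derivative in the interior. That is, along any smooth curve in $0<a<b$ we need
$$u\,|\dot u/u|^r+pv\,|\dot v/v|^r\le qa\,|\dot a/a|^r+pb\,|\dot b/b|^r.\tag{3.4}$$
Put $m=\dot u/u$, $y=\dot R/R$, $y_0=\dot a/a-m$ and $t=R^{-\gamma}\in(0,1)$. Then
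$$\dot b/b=m+y,\qquad \dot v/v=m+\lambda y,\qquad\text{where }\lambda=1+\frac{2\gamma t}{1-t}.$$
Differentiating $u+pv=qa+pb$ gives $qay_0+pby=pv\lambda y$. Let
$$\Delta(z)=|m+z|^r-|m|^r-r\,m^{\langle r-1\rangle}z\ \ge0.$$
The constant and linear terms cancel, so the right side of (3.4) minus the left side equals
$$qa\,\Delta(y_0)+pb\,\big(\Delta(y)-\kappa\,\Delta(\lambda y)\big).$$
It remains to show that $\kappa\Delta(\lambda y)\le\Delta(y)$. We may assume $y\ne0$.

Taylor's formula gives
$$\Delta(y)=r(r-1)y^2\int_0^1(1-\sigma)|m+\sigma y|^{r-2}\,d\sigma\ge\tfrac12r(r-1)\,y^2(|m|+|y|)^{r-2}.$$
For real $X,Y$, not both zero,
$$|X^{\langle r-1\rangle}-Y^{\langle r-1\rangle}|\le2|X-Y|\max(|X|,|Y|)^{r-2}.$$
To see this, scale to $X=1\ge|Y|$ and consider the two signs of $Y$. Since $\max(|m|,|m+z|)\ge(|m|+|z|)/3$, it follows that $|\Delta'(z)|\le6r|z|(|m|+|z|)^{r-2}$. Hence, for $\sigma\ge1$,
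$$\frac{d}{d\sigma}\Delta(\sigma y)\le6r\sigma y^2(|m|+|y|)^{r-2}\le\frac{12\sigma}{r-1}\Delta(y)=\frac{\sigma}{2\gamma}\Delta(y).$$
Integrating from $1$ to $\lambda$ gives
$$\Delta(\lambda y)\le\Big(1+\frac{\lambda^2-1}{4\gamma}\Big)\Delta(y).$$
Finally, $\kappa=(1-t)^2$, so
$$\kappa\,\frac{\lambda^2-1}{4\gamma}=t(1-t)+\gamma t^2\le t\le1-\kappa .$$
This proves (3.4).

*Property 3.* Let $\ell(z)=z\log z-z+1$, so that $\ell(z)\le(z-1)^2$. By (3.2),
$$\operatorname{Ent}(a,b-v)=u\big(q\,\ell(a/u)+p\,\ell(w)\big).$$
Also $1-a/u=p(w-1)/q$ lies in $[0,\min(1,w-1)]$. Therefore, for $R>1$,
$$\frac{\operatorname{Ent}(a,b-v)}{pv}\le\frac{(w-1)\min(1,w-1)+\ell(w)}{R\,\kappa(R)}.$$
The right side depends only on $R$ and $r$, and is continuous on $(1,\infty)$. It is bounded as $R\to1$, because the numerator is $O((R-1)^2)$ and $\kappa\sim\gamma^2(R-1)^2$. It tends to $0$ as $R\to\infty$, because $w\le2R^{1-\gamma}$. This proves the first claim, which is trivial when $R=1$.

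If $p=\frac12$, then
$$b-a=u(R+w-2)\le2b(1-1/R)\le2b\sqrt\kappa/\gamma.$$
Using $\ell(z)\le(z-1)^2$ again, we get $\operatorname{Ent}(a,b)\le(b-a)^2/(2b)\le2v/\gamma^2$.

*Property 4.* The left side equals $\operatorname{Ent}(a,b-v)+pb\,H(\kappa)$, where $H$ is the binary entropy function. Since $r<2$, we have $H(\kappa)=O_r(\kappa^{r/2})$ on $[0,1]$. Now apply Property 3 and (3.3), and enlarge $C_0$. ∎

### Setting up the induction

Fix
$$M=\max\{12,\ C_0+3,\ 2/(r-1)\}.$$
For $0<\delta\le1$ and $\eta=e^{-M/\delta}$ we have
$$\eta\le\delta,\qquad C_0+\eta+\delta\log(6\eta/\delta)\le0,\tag{3.5}$$
the second because $\delta\log(6/\delta)\le\log6<2$. Put
$$\Psi(f)=\mathbf E\Big[f\log\frac f{N(f)}\Big]-M\mathcal E(f),\qquad W(g,f)=\mathbf E[f\log g]+\delta\Psi(f).$$
Both are homogeneous of degree one in $f$, and vanish at $f=0$. Theorem 4 asserts that $W(g,f)\le0$.

Replacing $g$ by $(g+t)/(1+t)$ and letting $t\downarrow0$, we may assume $g>0$. We use induction on $n$. For $n=0$ we have $g\le1$ and $\Psi=0$, so the claim holds.

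For $n\ge1$, let $f_0,f_1,g_0,g_1$ denote the restrictions to $x_n=0$ and $x_n=1$. The functions $\bar g=qg_0+pg_1$ and $e^{-\eta}g_1$ are $\eta$-flat on $\{0,1\}^{n-1}$. In the uniform setting, so is $e^{-\eta}g_0$.

**Lemma 6.** *Let $N(f)=1$, and in the monotone setting assume that $f$ is increasing. Apply Lemma 5 pointwise to $a=\min(f_0,f_1)$ and $b=\max(f_0,f_1)$, obtaining functions $u,v$ on $\{0,1\}^{n-1}$. Then $p\,\mathbf Ev\le\mathcal E_n(f)$, and*
$$\Psi(f)\le\Psi(u)+p\Psi(v)+p\,(\mathbf Ev)\log N(v).\tag{3.6}$$

*Proof.* The first claim follows from Property 1.

In the monotone setting, $(a,b)=(f_0,f_1)$. In the uniform setting $p=q$, and sorting two pairs of numbers does not increase their $\ell^r$ distance. So in both settings Property 2, applied on each edge, gives
$$\mathcal E(u)+p\,\mathcal E(v)\le q\,\mathcal E(f_0)+p\,\mathcal E(f_1)=\mathcal E(f)-\mathcal E_n(f).$$
Property 4 gives
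$$\mathbf E[f\log f]-\mathbf E[u\log u]-p\,\mathbf E[v\log v]\le C_0\,\mathcal E_n(f).$$
Finally, $N(u)\le N(qf_0+pf_1)\le1$. These three bounds give (3.6), since $M\ge C_0$. ∎

## 4. Proof of Theorem 4 in the uniform setting

Normalize so that $\mathbf Ef=1$, and take $u,v$ from Lemma 6.

**Case 1: $\mathcal E_n(f)\ge\eta/\delta$.** We fix the last coordinate. By convexity and Property 3,
$$\operatorname{Ent}(\mathbf Ef_0,\mathbf Ef_1)\le\mathbf E\operatorname{Ent}(f_0,f_1)\le C_0\,p\,\mathbf Ev\le C_0\,\mathcal E_n(f).$$
By the induction hypothesis,
$$\begin{aligned}W(g,f)&=\tfrac12\sum_{j=0}^1W(e^{-\eta}g_j,f_j)+\eta+\delta\operatorname{Ent}(\mathbf Ef_0,\mathbf Ef_1)-M\delta\,\mathcal E_n(f)\\&\le\delta(1+C_0-M)\,\mathcal E_n(f)\le0.\end{aligned}$$

**Case 2: $\mathcal E_n(f)<\eta/\delta$.** Then $N(v)=\mathbf Ev\le2\eta/\delta$. By (3.1) and Property 3,
$$\mathbf E[f\log g]\le\mathbf E[(u+pv)\log\bar g]+C_0\,p\,\mathbf Ev.$$
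Combining this with (3.6), the induction hypothesis and (3.5), we get
$$W(g,f)\le W(\bar g,u)+pW(\bar g,v)+p\,(\mathbf Ev)\big(C_0+\delta\log(2\eta/\delta)\big)\le0.\qquad∎$$

## 5. Proof of Theorem 4 in the monotone setting

Assume the theorem in all dimensions below $n$, and fix an $\eta$-flat $g>0$. Let $f$ maximize the continuous function $W(g,\cdot)$ on the simplex $\{f\ge0:\mathbf Ef=1\}$. Suppose, for a contradiction, that the maximum $\omega$ is positive.

### Step 1. Positivity and a restriction inequality

Suppose $f$ vanishes somewhere. Choose a zero $x$ that has a neighbour where $f>0$, and raise $f(x)$ to a small $t>0$. The energy falls by at least $ct^{1/r}$ for some $c>0$. All other terms, and the normalization, change by $O(t\log(1/t))$. Since $r>1$, this contradicts maximality. So $f>0$ everywhere.

On the simplex, $W(g,f)=\Phi(f)-\delta\log N(f)$, where
$$\Phi(f)=\mathbf E[f\log g]+\delta\,\mathbf E[f\log f]-M\delta\,\mathcal E(f).$$
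The function $\Phi$ is $C^1$ on positive functions. Put $\rho_i(x)=f(x^i)/f(x)$ and
$$a_i(x)=c(x_i)\big(1-\rho_i(x)^{1/r}\big)^{\langle r-1\rangle},\qquad c(1)=1,\quad c(0)=p/q.$$
Direct computation on each edge shows that the derivative of $\mathcal E_i$ at $f$ in a direction $\xi$ is $\mathbf E[a_i\xi]$, and that $\mathbf E[a_if]=\mathcal E_i(f)$. Set
$$G=\log g+\delta\log f-M\delta\sum_ia_i .$$
Then $\mathbf E[fG]=\Phi(f)$. If $\mathbf E\xi=0$, the derivative of $\Phi$ in direction $\xi$ is $\mathbf E[G\xi]$.

Write $\langle F\rangle_S=\mathbf E_S[fF]/\mathbf E_Sf$, and let $f_S,g_S$ be the restrictions to $Q_S$. For $i\notin S$ we have $\mathbf E_S[a_if]=\mathcal E_i(f_S)$. The function $e^{-\eta|S|}g_S$ is $\eta$-flat. So for $S\neq\emptyset$ the induction hypothesis gives $W(e^{-\eta|S|}g_S,f_S)\le0$. After division by $\mathbf E_Sf$, this reads
$$\langle G\rangle_S\le\eta|S|+\delta\log N(f_S)-M\delta\sum_{i\in S}\langle a_i\rangle_S.\tag{5.1}$$

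We record two estimates for $i\in S$. On $Q_S$, if $\rho_i\le1$ then $a_i\ge1-\rho_i^{1/r}\ge(1-\rho_i)/2$, and if $\rho_i\ge1$ then $a_i\ge-\rho_i$. Thus on $Q_S$,
$$a_i\ge\frac{1-3\rho_i}2\ \text{ always},\qquad a_i\ge\frac{1-\rho_i}2\ \text{ when }\rho_i\le1.\tag{5.2}$$
Also $\mathbf E_{S\setminus\{i\}}f=(p+q\langle\rho_i\rangle_S)\,\mathbf E_Sf$. Hence, for $\theta\le1$,
$$\mathbf E_{S\setminus\{i\}}f\le\theta\,\mathbf E_Sf\quad\Longrightarrow\quad\langle\rho_i\rangle_S\le\theta.\tag{5.3}$$

### Step 2. $N(f)=1$ and $G\equiv\omega$

Call $S$ *tight* if $6^{-|S|}\mathbf E_Sf=N(f)$. Let $S$ be tight and nonempty. For $i\in S$, (5.3) gives $\langle\rho_i\rangle_S\le\frac16$, and then (5.2) gives $\langle a_i\rangle_S\ge\frac14$. Moreover $N(f_S)\le6^{|S|}N(f)$. Since $M\ge12$, $\eta\le\delta$ and $\omega>0$, (5.1) yields
$$\langle G\rangle_S\le\delta\log N(f)+|S|\big(\eta+\delta\log6-M\delta/4\big)\le\delta\log N(f)<\Phi(f).\tag{5.4}$$

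Consider the direction $\xi=f\cdot(G-\Phi(f))$. We have $\mathbf E\xi=0$, and (5.4) gives $\mathbf E_S\xi<0$ for every nonempty tight $S$. So for small $t>0$, the function $f+t\xi$ lies in the simplex and satisfies $N(f+t\xi)\le N(f)$.

The derivative of $\Phi$ in direction $\xi$ is $\mathbf E[f(G-\Phi(f))^2]$. By maximality it must vanish, so $G\equiv\Phi(f)$. Then (5.4) shows that no nonempty set is tight. Therefore $N(f)=\mathbf Ef=1$ and $G\equiv\omega$.

### Step 3. $f$ is increasing

Put $\psi=f^{1/r}$ and fix $i$. Among pairs $x$ and $y=x^i$ with $x_i=0$, choose one maximizing $R=\psi(x)/\psi(y)$. Suppose $R>1$.

For $j\ne i$, maximality gives $\psi(x^j)/\psi(x)\le\psi(y^j)/\psi(y)$. As $x_j=y_j$, this implies $a_j(x)\ge a_j(y)$. Also $a_i(x)\ge0$, $a_i(y)=-(R-1)^{r-1}$, and $g(x)\le g(y)$. Consequently
$$0=G(x)-G(y)\le\delta r\log R-M\delta(R-1)^{r-1}.$$
But $(r-1)\log R\le R^{r-1}-1\le(R-1)^{r-1}$, and $M>r/(r-1)$. So the right side is negative, a contradiction.

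### Step 4. Fixing coordinates barely increases $f$

Let
$$\sigma=\max_{S\ne\emptyset}\frac{\log\mathbf E_Sf}{|S|},$$
and let $S$ attain the maximum. Steps 2 and 3 give $0\le\sigma\le\log6$. It follows that $N(f_S)\le e^{\sigma|S|}$.

For $i\in S$, (5.3) gives $\langle\rho_i\rangle_S\le e^{-\sigma}$, and Step 3 gives $\rho_i\le1$ on $Q_S$. By (5.2),
$$\langle a_i\rangle_S\ge\frac{1-e^{-\sigma}}2\ge\frac{\sigma}{2(1+\sigma)}\ge\frac\sigma6 .$$
Now (5.1) gives
$$0<\omega=\langle G\rangle_S\le|S|\big(\eta+\delta\sigma-M\delta\sigma/6\big)\le|S|(\eta-\delta\sigma).$$
Hence $\sigma<\eta/\delta\le1$.

### Step 5. Splitting the last coordinate

By Steps 2 and 3, Lemma 6 applies. Let $T\subset[n-1]$. Using $v\le f_1-f_0$, $q\ge\frac12$, $\mathbf E_Tf\ge1$ and $\sigma\le1$, we get
$$\mathbf E_Tv\le\frac{\mathbf E_{T\cup\{n\}}f-\mathbf E_Tf}{q}\le2\big(e^{\sigma(|T|+1)}-1\big)\le2\sigma e^{|T|+1}\le6\sigma\cdot6^{|T|}.$$
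Thus $N(v)\le6\eta/\delta$.

Apply (3.1) to the pair $(f_0,f_1-v)$, whose weighted mean is $u$. By Property 3,
$$\mathbf E[f\log g]\le\mathbf E[u\log\bar g]+p\,\mathbf E[v\log g_1]+C_0\,p\,\mathbf Ev.$$
Combining this with (3.6) gives
$$\omega\le W(\bar g,u)+pW(e^{-\eta}g_1,v)+p\,(\mathbf Ev)\big(C_0+\eta+\delta\log(6\eta/\delta)\big).$$
The right side is at most $0$, by the induction hypothesis and (3.5). This contradiction completes the proof of Theorem 4, and with it the proofs of Theorem 1 and Corollary 2. ∎

## 6. Proof of Theorem 3 for $\beta>\frac12$

The case $\beta=1$ is Corollary 2. Let $\frac12<\beta<1$, and put
$$r=3-2\beta\in(1,2),\qquad s=L^{1/\beta}\log(1/\alpha)\ge\log2.$$
Write $h=h_A$. Then $\mathbf Eh^\beta\le\alpha s^\beta$, and Jensen's inequality on $A$ gives $\mathbf E\sqrt h\le\alpha\sqrt s$. We will smooth $\mathbf 1_A$ into a function with small energy $\mathcal E$ and apply (2.2).

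Let $P_\tau$ be the Markov operator that resamples each coordinate independently with probability $1-e^{-\tau}$, and put $\varphi_\tau=P_\tau\mathbf 1_A$. Let $D_i\varphi$ be the value of $\varphi$ at $x_i=1$ minus its value at $x_i=0$. Let $\chi_i(x)=\mathbf 1\{x\in A,\ x^i\notin A\}$, so that $h=\sum_i\chi_i$.

Put $I(x)=[n]$ in the uniform setting, and $I(x)=\{i:x_i=1\}$ in the monotone setting. In both, $\chi_i(x)=1$ implies $i\in I(x)$.

**A gradient bound.** Let $F$ be the multilinear extension of $\mathbf 1_A$. Put $\rho=e^{-\tau}$ and $m_i=\rho x_i+(1-\rho)p$. Then $\varphi_\tau(x)=F(m)$ and $D_i\varphi_\tau(x)=\rho\,\partial_iF(m)$. Bessel's inequality for the product measure with means $m_i$ gives
$$\sum_im_i(1-m_i)\,(\partial_iF(m))^2\le\tfrac14.$$
For $i\in I(x)$ we have $m_i(1-m_i)\ge\rho(1-\rho)/2$. Hence
$$\sum_{i\in I(x)}(D_i\varphi_\tau(x))^2\le\frac{\rho}{2(1-\rho)}\le\frac1{2\tau}.\tag{6.1}$$

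**Smoothing keeps most of $A$.** This step follows Ledoux's proof of Buser's inequality [17]. By Cauchy–Schwarz and (6.1),
$$\frac d{d\tau}\mathbf E[\mathbf 1_A(1-\varphi_\tau)]=pq\sum_i\mathbf E[D_i\mathbf 1_A\,D_i\varphi_\tau]\le\mathbf E\sum_i\chi_i|D_i\varphi_\tau|\le\frac{\mathbf E\sqrt h}{\sqrt{2\tau}}.$$
So $\mathbf E[\mathbf 1_A(1-\varphi_\tau)]\le\alpha\sqrt{2\tau s}$.

Now set $\theta=1-2^{-\varepsilon/2}\le\frac12$, $\tau=\theta^2/(32s)$ and $\varphi=\varphi_\tau$. Define
$$f=\Big(\frac{(\varphi-1+\theta)_+}{\theta}\Big)^r,\qquad B=\{\varphi>1-\theta\}.$$
In the monotone setting $B$ is increasing. By Markov's inequality, $\varphi\ge1-\theta/2$ on at least half of $A$, and $\mu(B)\le2\alpha$. Thus $\mathbf Ef\ge\alpha/8$. Since $0\le f\le\mathbf 1_B$, we have $N(f)\le1$, and Jensen's inequality on $B$ gives
$$-\frac{\mathbf E[f\log(f/N(f))]}{\mathbf Ef}\le\log\frac{\mu(B)}{\mathbf Ef}\le\log16\le4s.\tag{6.2}$$

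**The energy of $f$.** Assign each edge in direction $i$ to one of its endpoints. In the monotone setting choose the upper endpoint. In the uniform setting choose an endpoint at which $P_\tau\chi_i$ is largest. Let $J(x)\subset I(x)$ be the set of directions of the edges assigned to $x$. We claim that
$$|D_i\varphi(x)|\le2P_\tau\chi_i(x)\qquad(i\in J(x)).$$
In the monotone setting, $P_\tau\chi_i(x)=m_i\,\partial_iF(m)\ge D_i\varphi(x)\ge0$. In the uniform setting,
$$|D_i\varphi(x)|\le P_\tau|D_i\mathbf 1_A|(x)=P_\tau\chi_i(x)+P_\tau\chi_i(x^i).$$
This proves the claim.

The $\ell^{1/\beta}$ norm of $(\chi_i)_i$ is $h^\beta$. So Hölder's inequality, Minkowski's inequality and (6.1) give
$$\sum_{i\in J(x)}|D_i\varphi|^r\le\Big(\sum_{i\in J(x)}|D_i\varphi|^{1/\beta}\Big)^\beta\Big(\sum_{i\in J(x)}|D_i\varphi|^2\Big)^{1-\beta}\le2(2\tau)^{\beta-1}P_\tau(h^\beta)(x).$$
The weight of an edge in $\mathcal E$ equals the measure of its assigned endpoint. Therefore
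$$\mathcal E(f)\le\theta^{-r}\,\mathbf E\sum_{i\in J(x)}|D_i\varphi(x)|^r\le2\theta^{-r}(2\tau)^{\beta-1}\alpha s^\beta\le8\theta^{-3}\alpha s.\tag{6.3}$$

**Conclusion.** By (2.2), (6.2) and (6.3), some admissible $Q$ satisfies
$$\eta\operatorname{codim}Q+\log\frac1{\mu(B\mid Q)}\le\delta\,(64M\theta^{-3}+4)\,L^{1/\beta}\log\frac1\alpha .$$
Choose $\delta=\delta(\beta,L,\varepsilon)$ so that the right side is at most $\frac\varepsilon2\log(1/\alpha)$. Then $\operatorname{codim}Q\le\eta^{-1}\log(1/\alpha)$. Since $\alpha\le\frac12$,
$$\mathbf E_Q\varphi\ge(1-\theta)\,\alpha^{\varepsilon/2}\ge\alpha^\varepsilon .$$
The number $\mathbf E_Q\varphi$ is a weighted average of the densities of $A$ in the subcubes that fix the same coordinates as $Q$. One of these densities is therefore at least $\alpha^\varepsilon$. In the monotone setting, the largest is the density in $Q$ itself. So $K=1/\eta$ works. ∎

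## 7. Sharpness

Both examples use $p=\frac12$.

**The tradeoff in Theorem 1.** We use the dual tribes example discussed in [12]. Divide the coordinates into $k$ blocks of size $w$, and let $A$ be the event that every block contains a $1$. Then
$$s=\frac{kw}{2^w-1}.$$
A subcube of codimension at most $k/2$ leaves at least $k/2$ blocks untouched. The density of $A$ in it is therefore at most
$$(1-2^{-w})^{k/2}\le e^{-s/(4w)}.$$
With $\delta=1/(5w)$, reaching density $e^{-\delta s}$ thus requires codimension greater than
$$\frac k2=\frac{2^w-1}{2w}\,s.$$
For large $w$ this is at least $e^{c/\delta}s$, with an absolute $c>0$. Since $k$ is arbitrary, the exponential dependence on $1/\delta$ is necessary even when $s$ is arbitrarily large.

**The critical exponent.** Let $n$ be odd and $A=\{x:\sum_i x_i>n/2\}$. Then $\alpha=\frac12$, and
$$\mathbf E\sqrt{h_A}=2^{-n}\binom n{(n+1)/2}\sqrt{\frac{n+1}2}=O(1).$$
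As $n\to\infty$, the density of $A$ tends to $\frac12$ uniformly over subcubes of bounded codimension. So Theorem 3 fails at $\beta=\frac12$ for every $\varepsilon<1$. Although subcubes minimize $\mathbf Eh_A^\beta$ for all $\beta\ge\frac12$ by [3], minimality up to a constant factor forces subcube structure only for $\beta>\frac12$.
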